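\documentclass[aps,pra,onecolumn,notitlepage]{revtex4-1}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\title{Superfluidity across two-dimensional soft-core dipolar stripes in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Whether stripes of tilted dipolar bosons in two dimensions are superfluid in the transverse direction has been disputed on the basis of small simulations. We prove that they are, for a continuum quantum gas whose dipolar interaction has a soft core. At any fixed temperature, and at sufficiently high density and weak coupling, the superfluid fractions along and across the stripes exceed a positive constant that does not depend on the system size. The one-body density matrix decays no faster than a small power of the distance in every direction. For an explicit potential with tilt angle $\alpha\simeq0.6$, we prove that the same Gibbs state has strongly modulated stripes, whose coherence length can be made arbitrarily large. The unsoftened $1/r^3$ interaction is not covered.
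\end{abstract}

\maketitle

Bomb\'in, Mazzanti and Boronat reported a Berezinskii--Kosterlitz--Thouless (BKT) transition in the stripe phase of two-dimensional (2D) tilted dipoles~\cite{BMB}. Cinti and Boninsegni objected that the stripes behave as independent chains~\cite{CB,Comment}. In their view the superfluid signal is a finite-size effect, the one-body density matrix (OBDM) decays exponentially across the stripes, and a dipolar supersolid needs a third dimension. The Reply~\cite{Reply} answered with a linear extrapolation of the transverse superfluid fraction $\rho_s^Y/\rho$ at one point, $nr_0^2=128$ and $\alpha=0.6$. Here we bound both disputed quantities from below, uniformly in the size, for a gas with the same dipolar tail and a soft core.

Phase-coherent stripes have since been observed in trapped samples~\cite{Exp1,Exp2}. They have been described in mean-field theory~\cite{MF}, and soft-core supersolids have been simulated at finite temperature~\cite{Peotta}. These works give no bound for the infinite quantum system. On the rigorous side, condensation has recently been established for dilute hard spheres in three dimensions~\cite{OAI}. BKT phases are known for classical lattice models~\cite{FS}, also on percolation clusters~\cite{DG,DEG}. We know of no published proof of superfluidity at positive temperature for a 2D continuum quantum gas, striped or not. Two remarks precede the results.

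First, the model. With $\hbar=m=k_B=1$, we take bosons on an $L\times L$ torus with
\begin{equation}
H=-\frac12\sum_j\nabla_j^2+\frac1\nu\sum_{i<j}V_L(\mathbf r_i-\mathbf r_j),
\end{equation}
where $V_L$ is the periodization of an even function $V$. We use the grand-canonical ensemble at fixed $\beta,\mu>0$, and the large parameter $\nu$ sets the density. We assume only
\begin{equation}\label{V}
0\le V(\mathbf r)\le C(1+r)^{-3},\qquad V\ge v_0>0\ \text{near the origin}.
\end{equation}
This includes $(1-3\sin^2\alpha\cos^2\theta)/r^3$ with $\sin^2\alpha\le1/3$, replaced by a positive constant inside a core, as in Ref.~\cite{Blockade} for $\alpha=0$. The superfluid fraction is given by the winding estimator~\cite{PC}, $\rho_s^Y/\rho=L^2\langle W_y^2\rangle/(\beta\langle N\rangle)$, and likewise for $X$. For two squares $u,v$ of side $\ell$, the averaged OBDM is $n_1(u,v)=\ell^{-4}\int_u\int_v\langle\psi^\dagger(x)\psi(y)\rangle\,dx\,dy$.

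Second, the method. We find an exact model of integer currents inside the path integral, with random sources and rare but dependent defects, and show that its winding number fluctuates. Neutralizing charges scale by scale, with spin waves that are constant on smaller clusters, is the idea of Fr\"ohlich and Spencer~\cite{FS}. Shifted heights were treated in Ref.~\cite{GS}. We organize the scales with the islands of G\'acs~\cite{Gacs}. We also use bonds of Edwards--Sokal type~\cite{ES} and density bounds in the spirit of Ruelle and Park~\cite{RP}. The versions we need are proved below.

\medskip\noindent\textbf{Theorem 1.} \emph{Fix $V$ obeying \eqref{V} and $\beta,\mu>0$. There are positive constants $c,C,\ell_0,\nu_0,L_0$ such that, for all $\nu\ge\nu_0$ and $L\ge L_0$,}
\begin{equation}\label{main}
\rho_s^X/\rho\ge c,\qquad \rho_s^Y/\rho\ge c .
\end{equation}
\emph{Moreover, the torus can be tiled by squares of side $\ell\in[\ell_0,2\ell_0]$ such that any two of them, with centers at distance $0<d\le L/10$, satisfy}
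\begin{equation}\label{obdm}
n_1(u,v)\ge c\,\nu\,(2+d/\ell)^{-C/\nu}.
\end{equation}

To obtain stripes, let $R=(1+r^2)^{1/2}$, $0<\varepsilon\le1/5$, and
\begin{equation}\label{Veps}
V_\varepsilon(\mathbf r)=\frac{22-\varepsilon}{R^3}-\frac{27+21x^2}{R^5}+\frac{15}{R^7}.
\end{equation}
Its tail is $(22-\varepsilon)(1-3\sin^2\alpha\cos^2\theta)/r^3$ with $\sin^2\alpha=7/(22-\varepsilon)$, that is, $\alpha\simeq0.60$. Put $\rho_{\mathbf k}=(\nu L^2)^{-1}\sum_je^{-i\mathbf k\cdot\mathbf r_j}$ and
\[
\mathcal C(\mathbf r)=\sum_{\mathbf k\ne0}e^{-k}\langle|\rho_{\mathbf k}|^2\rangle\cos(\mathbf k\cdot\mathbf r).
\]
This is the correlation function of the density fluctuations, smoothed over the core. The fully modulated density $\nu(1+\cos3y)$ would give $\mathcal C=\frac12e^{-3}\cos3y$.

\medskip\noindent\textbf{Theorem 2.} \emph{Let $V=gV_\varepsilon$ and $\mu=2\pi(9-\varepsilon)g$, with $g\ge g_0(\varepsilon)$. For every $\beta>0$ and all sufficiently large $\nu$ and $L$, the bounds \eqref{main} and \eqref{obdm} hold together with}
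\begin{equation}\label{stripes}
\mathcal C(0)\ge\tfrac25e^{-3},\qquad
\left|\frac{\mathcal C(\mathbf r)}{\mathcal C(0)}-\cos3y\right|\le\sqrt\varepsilon\,r\quad\text{for all }\mathbf r .
\end{equation}

The stripes thus run along $x$, and $Y$ is the disputed direction.

We work in the Feynman--Kac representation~\cite{Ginibre}. A configuration $\gamma$ consists of a finite set of points, a permutation of them, and a trajectory $\omega$ of duration $\beta$ from each point to its image. For $N$ points the weight is $z^Ne^{-U(\gamma)}dx_1\cdots dx_N/N!$ times the Wiener measures $B_{xy}(d\omega)$. Here $z=e^{\beta\mu}$, and $U$ is the sum of the pair actions $U(\omega,\omega')=\nu^{-1}\int_0^\beta V_L(\omega-\omega')\,d\tau$. We write $\Prob,\E$ for the normalized measure, and $|\omega|$ for the largest unwrapped distance of $\omega$ from its start. Recall the Gaussian bound
\begin{equation}\label{gauss}
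B_{xy}(|\omega|\ge s)\le Ce^{-c(s^2+|x-y|^2)}.
\end{equation}
Constants never depend on $\nu$ or $L$. Sides of tilings are adjusted within a factor of two to fit $L$. The proof has six steps.

\begin{enumerate}

\item \emph{There are not too many trajectories.} Tile the torus by cells $i$ of side $b$, and let $N_i$ count the trajectories starting in $i$. For a function $f\ge0$ of one trajectory, set
\[
k_f(i,i')=zb^2\sup_{x\in i,\,y\in i'}\int f\,dB_{xy}.
\]
Let $t_i$ and $t_i'$ be the row and column sums of this matrix, and $\|f\|$ the sum of all its entries. If all $t_i,t'_i\le1/2$, then
\begin{equation}\label{ruelle}
\E\sum_{\gamma'\subset\gamma}e^{U(\gamma')}\prod_{\omega\in\gamma'}f(\omega)
\le\tfrac12\E\,e^{2\sum t_i(N_i+1)}+\tfrac12\E\,e^{2\sum t'_i(N_i+1)},
\end{equation}
where $\gamma'$ runs over all subsets of the trajectories.

To see this, drop the nonnegative interaction between $\gamma'$ and the rest. The terms with $n$ trajectories are then at most
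\[
\frac1{n!}\int\Big\langle\prod_{j=1}^n\psi(x_j)\prod_{j=1}^n\psi^\dagger(y_j)\Big\rangle\prod_{j=1}^n\Big(z\int f\,dB_{x_jy_j}\Big)dx_j\,dy_j .
\]
The correlation is a positive measure, so we may replace the kernels by their suprema over cells. With the normalized modes $a_i=b^{-1}\int_i\psi$, this gives $\frac1{n!}\sum\prod_jk_f(i_j,i'_j)\langle AA'^\dagger\rangle$, where $A=\prod a_{i_j}$ and $A'=\prod a_{i'_j}$. Now use $2\langle AA'^\dagger\rangle\le\langle AA^\dagger\rangle+\langle A'A'^\dagger\rangle$ and
\[
\sum_n\frac{t^n}{n!}a_i^n(a_i^\dagger)^n=(1-t)^{-a_i^\dagger a_i-1}\le e^{2t(N_i+1)} .
\]
The operators $a_i^\dagger a_i$ and $N_{i'}$ all commute, so \eqref{ruelle} follows.

Next, $s$ particles in a fixed square have potential energy at least $(cs^2-Cs)/\nu$, with constants that depend on the square. Indeed, divide it into pieces within which $V\ge v_0$ for every pair, and use the Cauchy--Schwarz inequality. Applied to the whole torus, this shows that
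\[
\Theta=\max_{S}\,|S|^{-1}\ln\E\exp\sum_{i\in S}N_i
\]
is finite, where $S$ runs over nonempty sets of cells. For $0\le t_i\le1$, the vector $t$ is a convex combination of indicators. Hence $\ln\E e^{\sum t_iN_i}\le\Theta\sum t_i$.

Trajectories that start in $i$ and have $|\omega|\le b$ stay in a square of side $3b$. For any $\Gamma>0$, the mutual action of $s$ of them is therefore at least $\Gamma s-C_\Gamma\nu$. Expand $\exp\sum_{i\in S}N_i=\sum_{\gamma'}\prod_{\omega\in\gamma'}(e-1)\mathbf 1_{\omega(0)\in S}$. Its mean is at most $e^{C_\Gamma\nu|S|}$ times the left side of \eqref{ruelle}, with
\[
f=2\,\mathbf 1_{\omega(0)\in S}\big(e^{-\Gamma}\mathbf 1_{|\omega|\le b}+\mathbf 1_{|\omega|>b}\big).
\]
By \eqref{gauss} we can choose $b$, and then $\Gamma$, so that $t_i,t'_i\le1/4$ and $\|f\|\le|S|/4$. Thus $\Theta\le C_\Gamma\nu+(\Theta+1)/2$, and so $\Theta\le C\nu$. Applying \eqref{ruelle} to $e^f-1$, we find a constant $t_*>0$ such that
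\begin{equation}\label{upper}
\E\exp\sum_{\omega\in\gamma}f(\omega)\le e^{C\nu\|f\|}\qquad\text{whenever }0\le f\le t_* .
\end{equation}
In particular $\langle N\rangle\le C\nu L^2$.

\item \emph{Large blocks are well populated.} Tile the torus by blocks $u$ of side $\ell$ and centers $x_u$. Call a family of events $E_u$ \emph{rare} if $\Prob(\bigcap_{u\in S}E_u)\le e^{-c\nu|S|}$ for every set $S$ of blocks and all large $\nu$. A finite union of rare families is rare. Define
\[
\kappa_u(\omega)=\frac1\beta\int_0^\beta\frac{d\tau}{(1+|\omega(\tau)-x_u|)^{3}},\qquad
K_u=\sum_{\omega}\kappa_u(\omega),\qquad Y_u=\sum_{\omega\not\subset u}\kappa_u(\omega),
\]
and let $s_u$ count the trajectories contained in $u$. We claim that, for suitable $\ell,c_1,C_1$,
\begin{equation}\label{rare}
\{K_u>C_1\nu\}\quad\text{and}\quad\{s_u<c_1\nu\}\quad\text{are rare.}
\end{equation}

With $d=|\omega(0)-x_u|$ we have $\kappa_u\le(1+|\omega|)^3(1+d)^{-3}$. If $\omega\not\subset u$, then also $(1+|\omega|)(1+d)\ge\ell/2$. Since $(1+d)^{-5/2}$ is summable over cells, \eqref{gauss} gives $\|\kappa_u\|\le C$ and $\|\kappa_u\mathbf 1_{\omega\not\subset u}\|\le C\ell^{-1/2}$. Moreover $\sum_u\kappa_u\le C$. These constants do not depend on $\ell$. By \eqref{upper} and Markov's inequality, $\{K_u>C_1\nu\}$ is rare for large $C_1$. Likewise $\{Y_u>c_1\nu\}$ is rare for any $c_1>0$, once $\ell$ is large.

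It remains to show that $E_u=\{s_u+Y_u\le2c_1\nu\}$ is rare. Let $Q_u$ be a square centered at $x_u$, of fixed size, on which the lowest Dirichlet eigenvalue of $-\nabla^2/2$ is $\mu/4$. For $\omega\subset Q_u$ we have $U(\omega,\omega')\le\beta C_2\kappa_u(\omega')/\nu$, with $C_2$ independent of $\ell$. Take $c_1=\mu/(16C_2)$ and $m=\lfloor c_1\nu\rfloor$.

On $\bigcap_{u\in S}E_u$, insert into each $Q_u$, $u\in S$, one permutation cycle of $m$ trajectories. A new trajectory has action at most $\beta\mu/8$ with the old ones, because $K_u\le s_u+Y_u$. For large $\ell$, it has action at most $\beta\mu/8$ with the new ones. The free weight of such a cycle is at least $z^me^{-m\beta\mu/4}/m$. If $M_u$ counts the cycles of length $m$ inside $Q_u$, it follows that
\[
\Prob\Big(\bigcap_{u\in S}E_u\Big)\Big(\frac{e^{m\beta\mu/2}}m\Big)^{|S|}\le\E\prod_{u\in S}M_u\le(C\nu)^{|S|}.
\]
The last step uses $M_u\le\nu e^{M_u/\nu}$ and \eqref{upper}. This proves \eqref{rare}. From now on $\ell$ is fixed, and constants may depend on it.

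\item \emph{Exchanges between blocks form an exact current model.} Call $\omega$ \emph{short} if $|\omega|\le4\ell$. We define a pair action $\bar U\ge U$ as follows. For short $\omega$ starting in $u$, set
\[
\bar U(\omega,\omega')=
\begin{cases}
\bar U_{uu'}:=C_3\nu^{-1}(1+|x_u-x_{u'}|)^{-3}&\text{if $\omega'$ is short and starts in $u'$},\\
C_3\nu^{-1}\kappa_u(\omega')&\text{if $\omega'$ is not short},
\end{cases}
\]
with $C_3$ large. If neither trajectory is short, set $\bar U=U$. For short $\omega$ starting in $u$,
\begin{equation}\label{Ubar}
\sum_{\omega'\in\gamma}\bar U(\omega,\omega')\le CK_u/\nu .
\end{equation}

Given $\gamma$, join each pair independently by a \emph{bond} with probability $1-e^{U-\bar U}\le\bar U$. A pair without a bond then has weight $e^{-\bar U}$. For $x,y$ in equal or adjacent blocks, the mass $B_{xy}(|\omega|\le4\ell)$ lies between two positive constants, the lower being $c_2$. Independently \emph{mark} each short trajectory with such endpoints, with probability $c_2/B_{xy}(|\omega|\le4\ell)$. Marked paths from $x$ to $y$ then have total mass exactly $c_2$.

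A marked trajectory without bonds belongs to the \emph{pool} of $u$ if both its endpoints lie in $u$. It is a \emph{link} if its endpoints lie in different blocks and its predecessor and successor in the permutation both belong to pools. All other trajectories are \emph{frozen}. Let $P_u$ be the size of the pool of $u$.

We first show that $\{P_u<c\nu\}$ is rare for small $c$. By \eqref{rare} we may assume $s_u\ge c_1\nu$ and $K_u\le C_1\nu$ for all $u\in S$. In each such $u$, choose as candidates $m=\lfloor\theta\nu\rfloor$ trajectories contained in $u$, with $\theta$ small. By \eqref{Ubar}, each candidate is marked and has no bond to a non-candidate with probability at least a constant $p_*>0$ that does not depend on $\theta$. These events are independent. The number of bonds between candidates is a sum of independent indicators with mean at most $C\theta m|S|\le p_*m|S|/100$. If $P_u<p_*m/4$ throughout $S$, then either at most $p_*m|S|/2$ candidates succeed, or there are at least $p_*m|S|/8$ such bonds. Chernoff's inequality bounds both probabilities by $e^{-c\nu|S|}$.

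Now condition on the following \emph{data}: the frozen trajectories with their marks and bonds, and the sets $X_u^-$ and $X_u^+$ of starting and end points of pool trajectories in $u$ that are not shared with links. Let $k_{uv}$ count the links from $u$ to $v$. Put $o_u=\sum_vk_{uv}$, $J_{uv}=k_{uv}-k_{vu}$ and $e_u=|X_u^+|$. Counting pool endpoints gives
\begin{equation}\label{div}
P_u=e_u+o_u,\qquad \operatorname{div}J(u)=\partial_u:=|X_u^-|-|X_u^+| .
\end{equation}
Any $k$ obeying \eqref{div} is allowed. So are any positions of the link endpoints in their blocks, and any of the $P_u!$ matchings of pool starting points to pool end points. None of these choices changes which trajectories are frozen. Integrating over them and over the paths, we obtain the weight
\begin{equation}\label{weight}
\prod_{(u,v)}\frac{(zc_2\ell^4)^{k_{uv}}}{k_{uv}!}\ \prod_u(e_u+o_u)!\,(zc_2)^{e_u+o_u}\ e^{-\bar E(k)} .
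\end{equation}
Here $\bar E$ is the sum of $\bar U$ over pairs that are not both frozen. Exactly $e_u+2o_u$ unfrozen trajectories start in $u$, so
\[
\bar E(k)=\text{const}+\sum_uh_uo_u+\tfrac12k\cdot\mathsf Qk,\qquad \mathsf Q_{(u,v),(u',v')}=4\bar U_{uu'} ,
\]
where $h_u$ depends only on the data. By \eqref{Ubar}, both $h_u$ and $(\mathsf Qk)_{uv}$ are at most $CK_u/\nu$.

Two auxiliary fields factorize \eqref{weight}. Choose $\lambda=C/\nu$ larger than the row sums of $\mathsf Q$, so that $\mathsf M=\lambda-\mathsf Q$ is positive with norm at most $2\lambda$. Then
\[
P_u!=\int_0^\infty\varrho_u^{P_u}e^{-\varrho_u}d\varrho_u,\qquad
e^{-k\cdot\mathsf Qk/2}=e^{-\lambda|k|^2/2}\int e^{\xi\cdot k}\,\mathcal N(0,\mathsf M)(d\xi),
\]
where $\mathcal N$ denotes a Gaussian law. Let $\mathcal F$ be generated by the data, $\varrho$ and $\xi$. Given $\mathcal F$, the $k_{uv}$ have the product weight
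\begin{equation}\label{product}
\prod_{(u,v)}p_{uv}(k_{uv}),\qquad p_{uv}(k)=\frac{t_{uv}^k}{k!}e^{-\lambda k^2/2},\qquad t_{uv}=z^2c_2^2\ell^4\varrho_ue^{\xi_{uv}-h_u},
\end{equation}
subject only to $\operatorname{div}J=\partial$.

Conversely, given the configuration, the $\varrho_u$ are independent Gamma variables of shape $P_u+1$, and $\xi$ has law $\mathcal N(\mathsf Mk,\mathsf M)$. We have $(\mathsf Mk)_{uv}\ge-CK_u/\nu$. The sum of $j$ distinct components of $\xi-\mathsf Mk$ falls below $-j$ with probability at most $e^{-j/4\lambda}$. Together with the bounds on $P_u$ and $K_u$, this shows that
\begin{equation}\label{trare}
\{\min_vt_{uv}<c_3\nu\}\quad\text{is rare for some }c_3>0 .
\end{equation}

The net current on an edge $e=(u,v)$ has weight $w_e(J)=\sum_{k-k'=J}p_{uv}(k)p_{vu}(k')$. This is log-concave, being a convolution of log-concave sequences. Suppose that $t_{uv},t_{vu}\ge c_3\nu$ and, by symmetry, that $J\ge0$. If $\E_J$ averages over the terms of the sum, the Cauchy--Schwarz inequality gives
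\[
\frac{w_e(J+1)w_e(J-1)}{w_e(J)^2}\ge e^{-\lambda}\Big(\E_J\sqrt{\tfrac k{k+1}}\Big)^2\ge e^{-\lambda}\Big(1-\E_J\tfrac1{k+1}\Big)^2 .
\]
Raising both $k$ and $k'\le k$ by one multiplies a term by $t_{uv}t_{vu}e^{-\lambda(k+k'+1)}/[(k+1)(k'+1)]$. This exceeds $2$ for $k\le c_4\nu$, with $c_4$ small. Hence $\E_J(k+1)^{-1}\le C/\nu$, and with $\eta=C/\nu$,
\begin{equation}\label{regular}
-\eta\le\ln\frac{w_e(J+1)w_e(J-1)}{w_e(J)^2}\le0\qquad\text{for all }J\in\mathbb Z .
\end{equation}

\item \emph{Rare defects do not suppress the winding.} Consider a random integer flow $J$ on a periodic $\Lambda\times\Lambda$ square lattice. Suppose that, given a $\sigma$-field $\mathcal F$, its law is proportional to $\prod_ew_e(J_e)$ on $\{\operatorname{div}J=\partial\}$, with $w_e>0$ and $\partial$ measurable in $\mathcal F$. Call $e$ \emph{regular} if \eqref{regular} holds. Let $\Phi$ be the flux through a horizontal cut. Given two vertices $u,v$, let $Z_q$ be the total weight of flows with divergence $\partial+q(\delta_u-\delta_v)$.

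\medskip\noindent\textbf{Proposition.} \emph{There are absolute positive constants $\delta,\eta_0,\Lambda_0,c,C$ with the following property. Suppose that $\eta\le\eta_0$, $\Lambda\ge\Lambda_0$, and that every set $S$ of edges is entirely irregular with probability at most $\delta^{|S|}$. Then, for every $\mathcal F$-measurable $X$, every event $\mathcal A\in\mathcal F$ with $\Prob(\mathcal A)\ge3/4$, and $0<|u-v|\le\Lambda/10$,}
\begin{equation}\label{prop}
\E(\Phi+X)^2\ge\frac c\eta,\qquad
\E\Big[\mathbf 1_{\mathcal A}\frac{Z_1+Z_{-1}}{Z_0}\Big]\ge(2+|u-v|)^{-C\eta}.
\end{equation}

\emph{Proof.} We repeatedly split the weight into nonnegative terms and record which term is taken. This record, together with $\mathcal F$, is the \emph{history}. The scales are $r_{k+1}=r_k^{3/2}$ and $R_k=r_{k+1}/10$. We first fix a large absolute $r_0$, then small $\theta$ and $\delta$, and finally a small $\eta_0$.

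\emph{Gaussian edges.} For a regular edge and $i\in\mathbb Z$, put
\[
w^{(i)}(J)=w(i)\Big[\frac{w(i+1)}{w(i)}\Big]^je^{-\eta j(j-1)/2},\qquad j=J-i .
\]
By \eqref{regular}, $w(J)e^{-\eta j(j-1)/2}\le w^{(i)}(J)\le w(J)$. Let $\pi(j)\propto e^{-\eta j^2/2\theta}$ be a probability on $\mathbb Z$. Then $\sum_i\pi(J-i)w^{(i)}(J)$ lies between $(1-\theta)w(J)$ and $w(J)$. Each term is a Gaussian in $J$, with variance parameter $\sigma^2=\theta/[(1+\theta)\eta]$. Split $w$ into these terms and the remainder. Call an edge \emph{defective} if it is irregular or takes the remainder. A set $S$ is entirely defective with probability at most $(\delta+\theta)^{|S|}$.

\emph{Real heights.} Add the flux through a vertical cut to the history. Fix a flow $J^0$ with that flux and divergence $\partial$. Then $J-J^0$ is the rotated gradient of an integer function $h$ on the dual lattice, defined up to a constant. It is periodic in $y$ and increases by $n=\Phi-\Phi(J^0)$ over one period in $x$.

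Write each edge weight as a Gaussian of parameter $\sigma^2$ times a ratio, which is constant unless the edge is defective. Write each Gaussian as a convolution of two, by introducing a real variable at the midpoint of the dual edge. At a dual site $x$ touching no defective edge, Poisson summation replaces the sum over $h_x$ by an integral over a real $\phi_x$, times $1+\zeta_x$. Here $\zeta_x$ depends on the four neighboring midpoints, and $|\zeta_x|\le p:=3e^{-\pi^2\sigma^2/4}$. Split $1+\zeta_x=(1-p)+(p+\zeta_x)$. The second term is at most a fraction $2p$ of the sum. At every other site, put $h_x=\lfloor\phi_x\rfloor$ and integrate over $\phi_x$.

We now have a real field $\phi$ on the subdivided dual lattice, taken modulo global integer shifts. Its weight is a product of local factors and
\[
G(\phi)=\exp\Big[-\sigma^{-2}\sum(d\phi-m)^2\Big].
\]
The sum runs over half-edges, and the centers $m$ are fixed by the history. Nonconstant local factors occur only at the set $A_0$ of sites that took the second term or touch a defective edge. With our choice of constants,
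\begin{equation}\label{A0}
\Prob(S\subset A_0)\le\big(2p+4\sqrt{\delta+\theta}\big)^{|S|}\le r_0^{-10|S|}.
\end{equation}

\emph{The inductive form.} At stage $k$, for each history, the weight of $(n,\phi)$ is $G(\phi)$ times nonnegative factors of two kinds.
\begin{itemize}
\item Each $x$ in a set $A_k$ carries a \emph{charged} factor. It depends only on $\phi$ in the disc $B(x,r_k)$ and is invariant under $\phi\to\phi+1$.
\item For $j<k$, each $x$ in a set $C_j$ carries a \emph{neutral} factor. It depends only on $\phi$ in $B(x,2r_j)$ and is invariant under all real shifts. Points of $C_j$ are more than $R_j$ apart.
\end{itemize}
This holds for $k=0$.

For each $x\in C_j$, let $\psi_j$ collapse $B(x,3r_j)$ to $x$ and stretch the rest of $B(x,R_j/2)$, linearly in the radius, onto that disc. Elsewhere $\psi_j$ is the identity. Set $\Psi_k=\psi_{k-1}\circ\dots\circ\psi_0$. This map moves points by at most $3\sum_{j<k}r_j\le r_k$. Its Lipschitz constant is at most $\prod_j(1-6r_j/R_j)^{-1}\le2$. Since $\Psi_j$ maps $B(x,2r_j)$ into $B(x,3r_j)$, the map $\Psi_k$ is constant on the disc of every neutral factor.

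\emph{Removing islands.} Call $x\in A_k$ isolated if no $y\in A_k$ has $r_k<|x-y|\le R_k$. By a fixed rule, choose a maximal set of isolated points more than $r_k$ apart. These \emph{centers} are then more than $R_k$ apart. The island of a center $x$ is $A_k\cap B(x,r_k)$. Let $F$ be the product of its charged factors.

Put $a(\cdot)=\chi(|\Psi_k(\cdot)-x|)$, where $\chi(s)$ equals $1$ for $s\le3r_k$, equals $0$ for $s\ge R_k/4$, and is linear in $\ln s$ between. Then $a=1$ on $B(x,2r_k)$ and $a=0$ outside $B(x,R_k/3-1)$. Also $a$ is constant on every neutral disc, and
\[
D(a):=\sum(da)^2\le C/\ln r_k .
\]
Along the line $\phi+sa$, the factor $F$ becomes $F(\phi+s)$, which has period one in $s$. No other factor changes. The weight $G$ is Gaussian in $s$, with variance $\sigma^2/2D(a)\ge c\sigma^2\ln r_k$. For large $\sigma$, Poisson summation therefore gives
\begin{equation}\label{average}
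\frac{\int G(\phi+sa)F(\phi+s)\,ds}{\int G(\phi+sa)\,ds}=\bar F(\phi)\,[1+\zeta(\phi)],\qquad
\bar F(\phi)=\int_0^1F(\phi+s)\,ds,\qquad|\zeta|\le p_k:=r_k^{-6}.
\end{equation}
Replace $F$ by \eqref{average}. The integral of the weight along each line is unchanged, and so is the joint law of $n$ and the history. The discs $B(x,R_k/3)$ are disjoint, so this can be done for all islands at once.

Now split $1+\zeta=(1-p_k)+(p_k+\zeta)$. With the first term, $x$ joins $C_k$ and carries the neutral factor $\bar F$. With the second, $x$ remains in $A_{k+1}$ and carries the charged factor $\bar F(p_k+\zeta)$, which depends only on $\phi$ in $B(x,R_k/3)$. The other points of the island are deleted, and points outside islands remain. This restores the inductive form. Given the history, $j$ specified islands all take the second term with probability at most $(2p_k)^j$.

\emph{Few points survive.} We claim that
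\begin{equation}\label{sparse}
\Prob(S\subset A_k)\le r_k^{-10|S|}\qquad\text{if the points of $S$ are more than $r_k$ apart.}
\end{equation}
For $k=0$ this is \eqref{A0}. A point of $A_{k+1}$ either is a center that took the second term, or has a partner in $A_k$ at a distance in $(r_k,R_k]$. There are at most $4R_k^2$ possible partners. If the points of $S$ are more than $r_{k+1}=10R_k$ apart, they and their partners are more than $r_k$ apart. Hence
\[
\Prob(S\subset A_{k+1})\le\big(4R_k^2r_k^{-20}+2p_kr_k^{-10}\big)^{|S|}\le r_k^{-15|S|}=r_{k+1}^{-10|S|}.
\]
Stop at the largest $k=k_*$ with $r_k\le\Lambda$. All discs used so far fit in the torus. Since $r_{k_*}>\Lambda^{2/3}$, the set $A_{k_*}$ is empty with probability at least $1-\Lambda^{2-20/3}\ge9/10$.

\emph{The winding.} On that event all factors are neutral. Lift $\Psi_{k_*}$ to the plane, and let $a$ be its first coordinate divided by $\Lambda$. Then $a$ increases by one over a period in $x$, is constant on every neutral disc, and has $D(a)\le C$. The map $(n,\phi)\mapsto(n+1,\phi+a)$ preserves Lebesgue measure and every factor except $G$. On each of its orbits, $n$ is therefore a discrete Gaussian with parameter $\sigma^2/2D(a)\ge c\sigma^2$. Its largest probability is at most $C/\sigma$, so its variance is at least $c\sigma^2$. This proves the first bound in \eqref{prop}.

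\emph{The sources.} Let $\iota$ be the unit flow along a shortest lattice path from $u$ to $v$. Apply all the operations above to the weight $\prod_ew_e/Z_0$ of the flows $J^0+q\iota+\nabla^\perp h$, simultaneously for $q=0,\pm1$. Each operation preserves the mass of each sector $q$. The probabilities of histories are the masses at $q=0$. In sector $q$ the height is multivalued, with branch points at $u$ and $v$. A factor whose disc avoids $u$ and $v$ is the same function of a local branch in all three sectors.

Keep the histories in $\mathcal A$ for which $A_{k_*}$ is empty and, for all $k<k_*$, no point of $A_k$ lies within $r_{k+1}$ of $u$ or $v$. By \eqref{sparse}, their probability is at least $3/4-1/10-8\sum_kr_k^{-7}\ge1/2$. For them, $\Psi_{k_*}$ is the identity near $u$ and $v$, and it changes distances to these points by at most a factor of two.

Let $\vartheta$ be the multivalued function $[\arg(\cdot-u)-\arg(\cdot-v)]/2\pi$, cut off smoothly between distances $2|u-v|$ and $3|u-v|$ from $u$. Put $a=\vartheta\circ\Psi_{k_*}$. Then $a$ is constant on the neutral discs, and $D(a)\le C\ln(2+|u-v|)$. The translations $\phi\to\phi\pm a$ map the sector $q=0$ onto the two other sectors and preserve all local factors. Finally,
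\[
G(\phi+a)+G(\phi-a)\ge2e^{-D(a)/\sigma^2}G(\phi).
\]
Integrating over the retained histories proves the second bound. \hfill$\square$

\item \emph{Proof of Theorem 1.} Apply the Proposition to the lattice of blocks, with $\eta=C/\nu$. By \eqref{trare} and \eqref{regular}, a set $S$ of edges is entirely irregular with probability at most $2^{|S|}e^{-c\nu|S|/4}$. This is at most $\delta^{|S|}$ for large $\nu$.

The winding number $W_y$ is the net number of crossings of a horizontal line, which we take along block boundaries. Pool trajectories contribute zero, links contribute $\Phi$, and the frozen contribution is $\mathcal F$-measurable. Hence $\langle W_y^2\rangle\ge c\nu$, and the same holds for $W_x$. Since $\langle N\rangle\le C\nu L^2$, this proves \eqref{main}.

For the OBDM, let $I_v=|X_v^-\cap X_v^+|$ count the junctions between two pool trajectories in $v$. Adding a junction, integrated over $v$, multiplies the weight by at least $zc_2\ell^2(P_v+1)e^{-CK_v/\nu}$. Therefore
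\[
c\nu\,\Prob\big(I_v\le j,\ P_v\ge c\nu,\ K_v\le C_1\nu\big)\le\E\big[I_v\mathbf 1_{I_v\le j+1}\big]\le j+1 .
\]
For small $c_5$ and large $\nu$, the event $\mathcal A=\{I_u,I_v\ge c_5\nu\}$ thus has probability at least $3/4$.

The function $\langle\psi^\dagger(x)\psi(y)\rangle$ is the normalized weight of open configurations. In these, one trajectory starts at $x$ with no predecessor, and one ends at $y$ with no successor. Take the data of a closed configuration and a junction $y\in v$. Remove $y$ from $X_v^-$, and add a point $x\in u$ to $X_u^-$. This produces the data of an open configuration, and the operation can be inverted. All $e_{u'}$ are unchanged, so \eqref{weight} and \eqref{product} are unchanged, while $\partial$ becomes $\partial+\delta_u-\delta_v$. Integrating over $x$ gives
\[
n_1(u,v)\ge\ell^{-2}\,\E\big[I_vZ_1/Z_0\big].
\]
Exchanging $u$ and $v$, and using $n_1(u,v)=n_1(v,u)$, gives the same bound with $I_uZ_{-1}$. Adding the two and applying \eqref{prop} proves \eqref{obdm}.

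\item \emph{Proof of Theorem 2.} Since $x^2\le R^2-1$,
\begin{equation}\label{pos}
R^3V_\varepsilon\ge1-\varepsilon-6R^{-2}+15R^{-4}\ge\tfrac25-\varepsilon\ge\tfrac15 .
\end{equation}
Thus $gV_\varepsilon$ obeys \eqref{V}, and Theorem 1 applies. The Fourier transform of $(r^2+s^2)^{-1/2}$ is $2\pi e^{-sk}/k$. Differentiating in $s$ and $x$ at $s=1$ gives
\[
\hat V_\varepsilon(\mathbf k)=2\pi e^{-k}\,[\Delta(\mathbf k)-\varepsilon],\qquad\Delta(\mathbf k)=(k-3)^2+7k_x^2/k .
\]
In particular $\mu=g\hat V_\varepsilon(0)$. The potential energy minus $\mu N$ is
\[
\mathcal E=g\nu L^2\Big[\tfrac12\sum_{\mathbf k}\hat V_\varepsilon(\mathbf k)|\rho_{\mathbf k}|^2-\big(\hat V_\varepsilon(0)+O(1/\nu)\big)\rho_0\Big].
\]

Take the coherent state with wave function $\sqrt{2\nu}\cos(qy/2)$, where $q\in(4\pi/L)\mathbb Z$ is closest to $3$. In it, $H-\mu N$ has mean
\[
E_{\rm tr}=g\nu L^2\big[-\tfrac12\hat V_\varepsilon(0)+\tfrac14\hat V_\varepsilon(0,q)+q^2/8g\big],
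\]
so the grand potential is at most $E_{\rm tr}$. By the Gibbs variational principle, the grand potential is also at least $\langle\mathcal E-N\rangle$ plus that of the ideal gas at chemical potential $-1$. Hence $\langle\mathcal E-N\rangle\le E_{\rm tr}+C_\beta L^2$.

By \eqref{pos}, $\sum\hat V_\varepsilon|\rho_{\mathbf k}|^2\ge\frac{2\pi}5\sum e^{-k}|\rho_{\mathbf k}|^2\ge\frac{2\pi}5\rho_0^2$. The energy bound then shows that $\langle\rho_0\rangle$ is bounded by an absolute constant for $g\ge1$ and large $\nu$. Completing the square in $\rho_0$ gives
\[
\sum_{\mathbf k\ne0}\hat V_\varepsilon(\mathbf k)\langle|\rho_{\mathbf k}|^2\rangle\le-\pi e^{-3}\varepsilon+O(1/g)+O_\beta(1/\nu)+O(1/L).
\]
Put $s_{\mathbf k}=e^{-k}\langle|\rho_{\mathbf k}|^2\rangle$. For large $g$, $\nu$ and $L$ we obtain
\[
\sum_{\mathbf k\ne0}\Delta(\mathbf k)\,s_{\mathbf k}\le\varepsilon\big[\mathcal C(0)-\tfrac25e^{-3}\big].
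\]
The left side is nonnegative, which proves the first bound in \eqref{stripes}.

The squared distance from $\mathbf k$ to the nearer of $(0,\pm3)$ is
\[
(k-3)^2+6(k-|k_y|)\le(k-3)^2+6k_x^2/k\le\Delta(\mathbf k).
\]
Hence $|\cos\mathbf k\cdot\mathbf r-\cos3y|\le r\sqrt{\Delta(\mathbf k)}$. Summing against $s_{\mathbf k}$ and using the Cauchy--Schwarz inequality proves the second bound.

\end{enumerate}

In summary, a translation-invariant 2D quantum gas with a tilted dipolar tail can form strongly modulated stripes and remain superfluid across them, at positive temperature and in the thermodynamic limit. Its OBDM decays at most algebraically in the transverse direction. For this gas the independent-chain picture of Ref.~\cite{Comment} is excluded, and the conclusion that Ref.~\cite{Reply} reached by extrapolation is a theorem.

The result has three limits. It concerns a bounded core at high density and weak coupling, so it does not decide the strongly coupled point $nr_0^2=128$ of the pure $1/r^3$ model. Stripe coherence is proved up to distances of order $\varepsilon^{-1/2}$, and we make no claim about the asymptotic decay of the density correlations. Finally, the constants in Theorem 1 depend on the temperature, and they are far too crude to locate $T_{BKT}$.

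\end{document}
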